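# Anomalous condensate fluctuations of hard core bosons: exact variance and limit distribution

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the condensate occupation $\hat N_0$ of a strongly interacting Bose system in three dimensions has variance $2\sum_{k\neq0}n_k^2$ to leading order, where $n_k$ is the exact momentum distribution. We also determine its non-Gaussian limit distribution. The system is the half filled lattice gas of hard core bosons, with a generic and arbitrarily weak tail added to the nearest neighbour hopping. The results hold in the thermodynamic limit at any temperature $T>0$ at which there is a condensate, and no effective theory is used. For a finite effective mass the variance is bounded above and below by multiples of $T^2V^{4/3}$. An example shows that the restriction to generic couplings cannot simply be dropped.

&nbsp;

The number $\hat N_0$ of condensed particles in a three dimensional Bose system is expected to fluctuate much more strongly than an ordinary extensive variable. Giorgini, Pitaevskii and Stringari [1] found $\langle\delta\hat N_0^2\rangle\propto T^2V^{4/3}$ within Bogoliubov theory. Meier and Zwerger [2] argued that at low temperature any superfluid obeys $\langle\delta\hat N_0^2\rangle=2\sum_{k\ne0}n_k^2$, and Zwerger [3] extended the argument to all $T<T_c$. Non-Gaussian distributions of the order parameter have been calculated in [4–6]. These calculations start from an effective theory of the long wavelength modes, and the anomalous scaling is still disputed [7,8]. Proofs are available for the ideal gas [9] and, recently, in the mean field limit, where the interaction is scaled by $1/N$. In that limit Deuchert, Nam and Napiórkowski [10] determined the Gibbs state, and Deuchert, Napiórkowski and Ruba [11] showed that the number of noncondensed particles fluctuates like the square of a Gaussian field. At fixed interaction and density, the published theorems known to us concern the leading order $V$. They give the existence of a condensate [12,13] or, for the Heisenberg ferromagnet, a law of large numbers for the modulus of the order parameter [14].

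Here we derive the Meier–Zwerger formula, with an error bound, from a microscopic Hamiltonian with infinitely strong repulsion. We also obtain the limit distribution of $\hat N_0$. The temperature need not be low. The proof has two main parts. Convexity of the free energy, used on every length scale, shows that for generic hopping only the longest wavelengths contribute. A Lee–Yang theorem then shows that each of these modes is a single real Gaussian variable.

We take hard core bosons on a periodic cubic lattice with $V=L^3$ sites, $L$ even, and set $\hbar=k_B=1$, $\beta=1/T$. The Hamiltonian is
$$H=-\sum_{x\neq y}t(x-y)\,b_x^\dagger b_y+U\sum_{\langle xy\rangle}(\hat n_x-\tfrac12)(\hat n_y-\tfrac12),\qquad 0\le U\le2 .\tag{1}$$
The state is $\rho=e^{-\beta H}/\mathrm{Tr}\,e^{-\beta H}$, with mean density $n=1/2$. Wave vectors are $k=2\pi\nu/L$ with integers $-L/2<\nu_i\le L/2$, and a prime excludes $k=0$. Let $\omega_k=2\sum_i(1-\cos k_i)$, $\kappa_j=4^{-j}$ and $Y_j(k)=\kappa_j/(\omega_k+\kappa_j)$. This is the Fourier transform of a Yukawa kernel $y_j(x)\ge0$ of range $2^j$ and unit sum. The hopping and the bare dispersion are
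$$t(x)=\delta_{|x|,1}+\sum_{j\ge0}g_j\kappa_jy_j(x),\qquad \varepsilon_k=\omega_k\Big(1+\sum_{j\ge0}g_jY_j(k)\Big),\tag{2}$$
with $0\le g_j\le1$. We write $n_0=\langle\hat N_0\rangle/V$ for the condensate density and $n_k$ for the mean occupation of a mode $k\ne0$.

Fix $T>0$ and $n_*>0$, and let $L$ be large. Positive constants $C,c$ depend only on $T$ and $n_*$, and all error terms are uniform in the couplings. Note that $\omega_k\le\varepsilon_k\le C\omega_k\ln L$. Draw the $g_j$ with $2^j\le L$ independently, each uniformly from a subinterval of $[0,1]$ of length at least $L^{-1/100}$. The other $g_j$ are arbitrary. We shall exhibit a set of *typical* couplings, of probability at least $1-L^{-1/100}$, for which $n_0\ge n_*$ implies three statements. First,
$$\langle\delta\hat N_0^2\rangle=2{\sum_k}'n_k^2+O\big(L^{4-1/200}\big).\tag{3}$$
Second, for each real $s$,
$$\big\langle e^{is\,\delta\hat N_0/L^2}\big\rangle=\mathsf E\exp\Big[is{\sum_k}'\frac{n_k}{L^2}(1-\xi_k^2)\Big]+o(1),\tag{4}$$
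where the $\xi_k$ are independent standard real Gaussians. Third, for each fixed $\nu\neq0$,
$$\max\Big\{\frac{n_0}{n},\,1-C\frac{\omega_k}{\varepsilon_k}\Big\}-o(1)\;\le\;\frac{2\varepsilon_kn_k}{T}\;\le\;1+o(1).\tag{5}$$

We begin with the known inequalities that will be needed. Write $b_x=S^{(1)}_x+iS^{(2)}_x$ and $S^{(3)}_x=\frac12-\hat n_x$, and let $S_x=(S_x^{(1)},S_x^{(2)})$. The real orthonormal functions $f_k(x)=V^{-1/2}(\cos k\cdot x+\sin k\cdot x)$ diagonalize every even convolution kernel. Put $\tilde S_k=\sum_xf_k(x)S_x$ and $P_k=\tilde S_k\cdot\tilde S_k\ge0$. The hopping term is $\sum_k\varepsilon_kP_k$ plus a constant, and $\sum_kP_k=V/2$. Moreover $\langle P_k\rangle=n_k$ for $k\ne0$, $\langle P_0\rangle=\langle\hat N_0\rangle$, and $\|\hat N_0-P_0\|\le\frac12$.

There is a basis in which $S^{(1)}$, $S^{(2)}$ and $iS^{(3)}$ are real. Since $U\ge0$ and Yukawa kernels are reflection positive, $H$ is reflection positive for all planes between lattice sites. This gives Gaussian domination and the chessboard estimate [12,15,16]:
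$$\mathrm{Tr}\,e^{-\beta H+\lambda\tilde S^{(1)}_k}\le e^{\lambda^2T/4\varepsilon_k}\,\mathrm{Tr}\,e^{-\beta H},\tag{6}$$
$$\Big\langle\prod_xF_x(S_x^{(1)})\Big\rangle\le\prod_x\Big\langle\prod_yF_x(S_y^{(1)})\Big\rangle^{1/V},\tag{7}$$
for real $\lambda$, $k\ne0$ and positive functions $F_x$. For self-adjoint $A$, the Duhamel function $(A,A)=\int_0^1\mathrm{Tr}(\rho^sA\rho^{1-s}A)\,ds$ and $D_A=\beta\langle[A,[H,A]]\rangle$ satisfy [12,17]
$$0\le\langle A^2\rangle-(A,A)\le\min\Big\{\tfrac1{12}D_A,\ \tfrac12\sqrt{(A,A)D_A}\Big\}.\tag{8}$$
For $A=\tilde S_k^{(1)}$ we have $D_A\le C$, and $(A,A)\le T/2\varepsilon_k$ by (6). Hence, for all couplings,
$$n_k\le C/\varepsilon_k\le CL^2/|\nu|^2 .\tag{9}$$

The argument of [12] shows that the hypothesis $n_0\ge n_*$ is not empty. Let $U=0$. The average of $TD_{\tilde S_k^{(1)}}$ over $k$ is then $\sum_{x\ne0}t(x)\langle S_0\cdot S_x\rangle$. Apart from sites carrying a total hopping $o(1)$, each $x$ has an even number $p\ge6$ of images $x'$ under the cubic group. The largest eigenvalue of $S_0\cdot\sum_{x'}S_{x'}$ is $\frac14\sqrt{p(p+2)}$, so $\langle S_0\cdot S_x\rangle\le1/(2\sqrt3)$. Also $\sum_{x\ne0}t(x)=V^{-1}\sum'\varepsilon_k$. Since $\varepsilon_k/\varepsilon_q$ lies between $1$ and $\omega_k/\omega_q$, the product $V^{-2}\sum'\varepsilon_k\sum'\varepsilon_q^{-1}$ is at most its value for $g=0$, which tends to Watson's integral $I=1.516\ldots$ The sum rule for $P_k$, the second bound in (8) and the Schwarz inequality now give
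$$n_0\ge\tfrac12-\big(I/4\sqrt3\big)^{1/2}-IT/6-o(1).$$
Thus $n_0\ge1/200$ for $U=0$, $T\le1/10$ and all $g_j$. From here on $T$ and $U$ are arbitrary again.

The first main step removes the short wavelengths. Bounding a variance by averaging over the conjugate coupling is a device from the theory of spin glasses [18]. Variances of high momentum modes have also been estimated from their means in the mean field Bose gas [10,19]. We apply this idea to each dyadic scale.

Let $Q_j=\sum_kY_j(k)P_k$. Up to a constant, $-\beta H$ depends on $g_j$ only through $\alpha_jQ_j$, where $\alpha_j=\beta\kappa_jg_j$. The zero mode cancels in $\Delta_j=Q_j-Q_{j+1}$, so (9) gives
$$0\le\langle\Delta_j\rangle\le C\kappa_j{\sum_k}'(\omega_k+\kappa_{j+1})^{-2}\le CV2^{-j}.$$
Its Duhamel variance is
$$(\delta\Delta_j,\delta\Delta_j)=\big(\partial_{\alpha_j}-\partial_{\alpha_{j+1}}\big)\langle\Delta_j\rangle .$$
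If $2^{j+1}\le L$, both $\alpha_j$ and $\alpha_{j+1}$ range over intervals of length at least $c\,4^{-j}L^{-0.01}$. Integrating each derivative over its own variable shows that the average of the Duhamel variance is at most $CV2^jL^{0.01}$. In the same way $0\le Q_0\le V/2$ gives the bound $CVL^{0.01}$ for $Q_0$.

Choose $J$ so that $K=L/2^J$ satisfies $\frac12L^{0.03}<K\le L^{0.03}$, and define
$$W(k)=Y_J(k)Y_{J+1}(k),\qquad Q=\sum_kW(k)P_k=\tfrac13(4Q_{J+1}-Q_J).$$
By the triangle inequality, the averaged Duhamel variance of $Q$ is at most $CV2^JL^{0.01}\le CL^{3.98}$. Both $Q$ and $H$ are sums of pair terms with uniformly summable coefficients, so $D_Q\le CV$. By (8) and Markov's inequality,
$$\langle\delta Q^2\rangle\le CL^{3.99}\tag{10}$$
with probability at least $1-L^{-0.01}$. We call the couplings typical if (10) holds. The rest of the proof concerns one fixed Hamiltonian satisfying (10) and $n_0\ge n_*$.

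To obtain commuting variables, we measure the phase at every site. With $|\theta\rangle=\bigotimes_x(|0\rangle+e^{i\theta_x}|1\rangle)$, the function $\langle\theta|\rho|\theta\rangle$ is a probability density with respect to $\prod_xd\theta_x/2\pi$. Its expectation $\mathsf E$ is invariant under translations, and under common rotations and reflections of the unit vectors $u_x=(\cos\theta_x,\sin\theta_x)$. Explicitly,
$$\mathsf E\prod_xF_x(u_x)=\Big\langle\prod_x\int\frac{d\theta}{2\pi}F_x(u)\,(1+2u\cdot S_x)\Big\rangle.\tag{11}$$
Set $X_k=L^{-1}\sum_xf_k(x)u_x$, so that $L^2\,\mathsf E|X_k|^2=\langle P_k\rangle+\frac12$.

The measurement adds little noise. Let $a=L^2\sum_kw(k)|X_k|^2$ with $w=W$ or $w(k)=\delta_{k,0}$. The isometry $\mathcal J\psi=\langle\theta|\psi\rangle$ gives $A=\mathcal J^\dagger a\mathcal J=\sum_kw(k)(P_k+\frac12)$. The projection $\Pi=\mathcal J\mathcal J^\dagger$ is a product of single site projections, so $1-\Pi\le\sum_x(1-\Pi_x)$. Only the terms of $a$ that contain $u_x$ contribute to $(1-\Pi_x)a\mathcal J$, and their sum is bounded by $C$. As in the Efron–Stein inequality,
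$$\|a\mathcal J-\mathcal JA\|^2=\|(1-\Pi)a\mathcal J\|^2\le CV .$$
The standard deviations of $a/L^2$ and $A/L^2$ therefore differ by $O(L^{-1/2})$. By Duhamel's formula, their characteristic functions differ by $O(|s|L^{-1/2})$. It suffices to study $|X_0|^2$ in place of $\hat N_0/L^2$, and by (10)
$$|X_0|^2=G-{\sum_k}'W(k)|X_k|^2,\qquad \mathrm{Var}\,G\le CL^{-0.01}.\tag{12}$$

We also need a bound on the tails of $X_k$ for $k\ne0$. In the basis where the $S_x^{(1)}$ are diagonal, $-H$ has nonnegative off-diagonal elements because $U\le2$. The Feynman–Kac formula then turns $A=\tilde S_k^{(1)}$ into a stationary random function $A(\tau)$ of imaginary time. By (6), its time average $\bar A$ obeys
$$\mathsf E\,e^{\lambda\bar A}\le e^{\lambda^2T/4\varepsilon_k}.\tag{13}$$
Furthermore $\mathsf E(A(0)-\bar A)^2=\langle A^2\rangle-(A,A)\le C$ and $|A(0)-\bar A|\le\sqrt V$, so $\mathsf E(A(0)-\bar A)^4\le CV$. By (11), the $u_x^{(1)}$ may be taken independent given the spins at $\tau=0$, with means $S_x^{(1)}$. Thus $X_k^{(1)}=\bar A/L+r_k$ with $\mathsf E\,r_k^4\le C/L$. Together with (13) and rotation invariance, this gives
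$$\mathsf E|X_k|^4\le C,\qquad \mathsf E\big[|X_k|^4;\,|X_k|>\ln L\big]\le C/L.\tag{14}$$

The second main step rests on a Lee–Yang property. We claim that $\mathsf E\exp\sum_x\mathbf h_x\cdot u_x\neq0$ in the two cases
$$\mathbf h_x=(z,0),\ \ \mathrm{Re}\,z>0;\qquad\quad \mathbf h_x=(h,\zeta\varphi_x),\ \ |\zeta|<h/2,\tag{15}$$
where $z,\zeta$ are complex, $-1\le\varphi_x\le1$, and $h>0$ is below a small absolute constant. This is a variant of the theorems of Asano, Suzuki and Fisher, and Dunlop [20], and we prove it by Asano's method.

Assign to an operator $O$ the polynomial $\sum O_{mm'}\prod_xp_x^{m_x}q_x^{m'_x}$, using the occupation basis. Call $O$ stable if this polynomial has no zeros when all variables have positive real part. Products and traces of operators are formed by contractions
$$c_0+c_1p+c_2q+c_3pq\ \mapsto\ c_0+c_3 .$$
Substitute $p=(1+p')/(1-p')$, and likewise for $q$. After clearing denominators we obtain $d_0+d_1p'+d_2q'+d_3p'q'$, with $d_0+d_3=2(c_0+c_3)$. If this has no zeros for $|p'|,|q'|<1$, then setting $p'=q'$ shows $|d_3|\le|d_0|\neq0$. Hence $d_0+rd_3\ne0$ for $0<r<1$. By Hurwitz's theorem, the contraction is either free of zeros or identically zero as a function of the remaining variables, including $z$ or $\zeta$. The same alternative survives the Trotter limit. Our final trace is positive for real fields, so it is enough to check that its elementary factors are stable.

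The Trotter factors of $e^{-\beta H}$ are $\exp[\tau(b_1^\dagger b_2+b_2^\dagger b_1)-2\sigma S_1^{(3)}S_2^{(3)}]$ with $0\le\sigma\le\tau$. After the substitution $q_i\to1/q_i$, their polynomial is proportional to the quadratic form
$$\mathcal Q=e^{-\sigma}(p_1p_2+q_1q_2)+\cosh\tau\,(p_1q_2+p_2q_1)+\sinh\tau\,(p_1q_1+p_2q_2).$$
Its eigenvalues are $\frac12(e^{-\sigma}\pm e^{\tau})$ and $\frac12(-e^{-\sigma}\pm e^{-\tau})$. Exactly one is positive, which implies stability [21]. Indeed, let $v,v'$ be real vectors, with $v$ having positive entries. If $\mathrm{Im}\,\mathcal Q(v+iv')=0$, then $v'$ is $\mathcal Q$-orthogonal to $v$. Since $\mathcal Q(v)>0$, this forces $\mathcal Q(v')\le0$, and so $\mathrm{Re}\,\mathcal Q(v+iv')>0$.

By (11), the field contributes at each site a nonzero multiple of $1+\lambda_+b^\dagger+\lambda_-b$. Here $\lambda_\pm=(\mathbf h^{(1)}\pm i\mathbf h^{(2)})I_1(\varrho)/\varrho I_0(\varrho)$, with $\varrho^2=\mathbf h\cdot\mathbf h$ and modified Bessel functions $I_0,I_1$. The polynomial vanishes only at $q=-(1+\lambda_+p)/(p+\lambda_-)$. It is therefore stable if
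$$\mathrm{Re}\,p+\mathrm{Re}\,\lambda_-+|p|^2\,\mathrm{Re}\,\lambda_++\mathrm{Re}(\lambda_+\bar\lambda_-p)>0\quad\text{for }\mathrm{Re}\,p>0 .$$
In the first case of (15), $\lambda_+=\lambda_-=I_0'(z)/I_0(z)$. This has positive real part because all zeros of $I_0$ are imaginary, so every term is positive. In the second case $\mathrm{Re}\,\lambda_\pm\ge h/5$ and $|\lambda_\pm|\le h$, so the two middle terms dominate the last. This proves the claim.

The Lee–Yang property requires a field, whereas we want the symmetric state. We now show that the field $h=L^{-9/4}$ hardly affects rotation invariant observables. Let $M=\sum_xu_x$, $R=|M|$ and $R_0^2=\mathsf ER^2$, so that $R\le V$ and $\sqrt{n_*}\,V\le R_0\le V$. Since $W(k)\le\min(1,CK^4/|\nu|^4)$, equations (9) and (12) give
$$\mathsf E|R-R_0|\le\frac{\mathsf E|R^2-R_0^2|}{R_0}\le CL^2\Big(1+{\sum_k}'\frac{W(k)}{|\nu|^2}\Big)\le CL^{2.03}.\tag{16}$$
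Put $Z(z)=\mathsf E\,e^{zM^{(1)}}=\mathsf E\,I_0(zR)$. By (15), $\Phi(z)=\ln[Z(z)/I_0(zR_0)]$ is analytic for $\mathrm{Re}\,z>0$; we take the branch that is real on the real axis. We estimate it on the half disc
$$\mathrm{Re}\,z\ge1/V,\qquad |z-1/V|\le h\ln L .$$

A crude bound holds throughout the half disc. The function $Z$ is even and of exponential type, and its zeros $\pm iz_m$ are imaginary. Hence $Z'/Z=\sum_m2z/(z^2+z_m^2)$. Since $|1\pm iz_m|\le3V|z\pm iz_m|$, we have $|Z'/Z|\le9V^2Z'(1)/Z(1)\le9V^3$. The same holds for $I_0(zR_0)$, so $|\Phi|\le CV^3$.

On the diameter $\mathrm{Re}\,z=1/V$ the function $\Phi$ is small. The asymptotics of the Bessel functions give $|I_1(\zeta)|\le C|\zeta|^{-1/2}$ for $0\le\mathrm{Re}\,\zeta\le1$, and $|I_0(\zeta)|\ge c|\zeta|^{-1/2}$ for $\sqrt{n_*}\le\mathrm{Re}\,\zeta\le1$. Integrating $I_0'=I_1$ between $zR_0$ and $zR$, we find
$$\Big|\frac{I_0(zR)}{I_0(zR_0)}-1\Big|\le C|z|\sqrt{R_0}\,\big|\sqrt R-\sqrt{R_0}\big|\le C|z|\,|R-R_0| .$$
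By (16), $|\Phi|\le C\eta$ on the diameter, where $\eta=L^{-0.22}\ln L$.

Seen from a point with $|z-h|\le h/2$, the circular arc has harmonic measure at most $C/\ln L$. The maximum principle for the subharmonic function $\ln|\Phi|$ therefore gives
$$|\Phi(z)|\le C\eta\,(V^3/\eta)^{C/\ln L}\le C'\eta\qquad\text{for }|z-h|\le h/2.\tag{17}$$

Let $\mathsf E_h$ be the expectation with the additional weight $e^{hM^{(1)}}/Z(h)$. On rotation invariant observables this weight may be replaced by $I_0(hR)/Z(h)$. The latter has mean one. Because $0\le(\ln I_0)'\le1$, it is at least $1-|\Phi(h)|-h|R-R_0|$. By (16) and (17) its mean distance from one is at most $C\eta$, and so
$$|\mathsf E_hF-\mathsf EF|\le C\eta\sup|F|\qquad\text{for rotation invariant }F.\tag{18}$$

In the field, the longitudinal components $X_k^{(1)}$ with $k\ne0$ are negligible. Cauchy's estimate applied to (17), together with $(\ln I_0)''(s)\le C/s^2$, gives $(\ln Z)''(h)\le C/h^2$. By (7) and (11),
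$$\ln\mathsf E\exp\sum_x\big(h+\lambda f_k(x)\big)u_x^{(1)}\le\frac1V\sum_x\ln Z\big(h+\lambda f_k(x)\big).$$
The two sides agree up to first order in $\lambda$. Comparing the second order terms gives
$$\mathsf E_h\big(X_k^{(1)}\big)^2\le\frac{(\ln Z)''(h)}{VL^2}\le CL^{-1/2}.\tag{19}$$

The transverse components are Gaussian, by the standard route from Lee–Yang zeros to a central limit theorem [22]. The function $\psi(\zeta)=\ln\mathsf E_h\exp(\zeta\sum_x\varphi_xu_x^{(2)})$ is even, is analytic for $|\zeta|<h/2$ by (15), and has $\mathrm{Re}\,\psi\le Vh/2$ there. The Borel–Carathéodory inequality gives
$$\big|\psi(\zeta)-\tfrac12\psi''(0)\zeta^2\big|\le CVh^{-3}|\zeta|^4\qquad\text{for }|\zeta|\le h/4 .$$
Take any distinct nonzero $k_1,\dots,k_p$. The characteristic function of $(X^{(2)}_{k_1},\dots,X^{(2)}_{k_p})$ at $s\in\mathbb R^p$ corresponds to $|\zeta|\le C_p|s|L^{-5/2}$. It thus differs from a Gaussian one by at most $C_pL^{-1/4}|s|^4$. This bound is trivial for $|s|\ge L^{1/16}$, so it holds for all $s$. By translation invariance the covariance is diagonal, with entries $v_k=\mathsf E_h(X_k^{(2)})^2$.

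Now let $F(X)=\int\hat F(s)e^{is\cdot X}ds$ be a function of $p$ planar vectors that is invariant under their common rotation. Combining the last bound with (18) and (19), we obtain in zero field
$$\big|\mathsf EF(X_{k_1},\dots,X_{k_p})-\mathsf EF(\sqrt{v_{k_1}}\xi_1e,\dots,\sqrt{v_{k_p}}\xi_pe)\big|\le C_p\,\eta\int|\hat F(s)|(1+|s|^4)\,ds,\tag{20}$$
where $e=(0,1)$. The choice $F=e^{-|X|^2}$ and Jensen's inequality give $(1+2v_k)^{-1/2}\ge c$, so $v_k\le C$.

To pass to moments, take a smooth radial function $\chi_1$ of compact support with $0\le\chi_1\le|X|^2$ and $\chi_1=|X|^2$ for $|X|\le1$. Put $\chi(X)=(\ln L)^2\chi_1(X/\ln L)$. By (14), $\chi(X_k)$ differs from $|X_k|^2$ by $O(L^{-1/2})$ in root mean square. For $F=\chi(X_k)$ and $F=\chi(X_k)\chi(X_q)$, the integral in (20) is $O(\ln^4L)$. Uniformly in $k,q\ne0$, it follows that
$$v_k=\frac{n_k}{L^2}+O(\eta\ln^4L),\qquad \mathrm{Cov}\big(|X_k|^2,|X_q|^2\big)=2\delta_{kq}\frac{n_k^2}{L^4}+O(\eta\ln^4L).\tag{21}$$

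We can now evaluate (12). Since $\sum_kW(k)\le CK^3$, the errors in (21) add up to at most $CK^6\eta\ln^4L\le CL^{-0.04}\ln^5L$. Since $1-W^2\le C\min(1,|\nu|^2/K^2)$, replacing $W$ by one in the diagonal terms costs $O(1/K)$ by (9). Therefore
$$\mathrm{Var}{\sum_k}'W(k)|X_k|^2=\frac2{L^4}{\sum_k}'n_k^2+O(L^{-0.03}).$$
This is bounded, so the covariance of the sum with $G$ is $O(L^{-1/200})$. This proves (3).

The same estimates show that the modes with $|\nu|>\nu_0$ contribute a variance of at most $C/\nu_0+o(1)$, both to (12) and to the sum on the right of (4). For the finitely many other modes $W(k)\to1$, and their joint distribution is given by (20) and (21). Letting first $L$ and then $\nu_0$ tend to infinity proves (4).

It remains to bound the momentum distribution at fixed $\nu$. Let $\sigma_k^2=T/2\varepsilon_k$, and pass to a subsequence on which the bounded ratio $n_k/\sigma_k^2$ tends to a limit $r$. Rescaling $X_k$ by $L/\sigma_k$ costs only powers of $\ln L$ in (20). Hence $LX_k/\sigma_k$ converges in distribution to $\sqrt r\,\xi\,(\cos\phi,\sin\phi)$, with an independent uniform angle $\phi$. Its first component has the same limit as $\bar A/\sigma_k$. By (13) and Fatou's lemma,
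$$\mathsf E\exp\big(\tfrac12\lambda^2r\cos^2\phi\big)\le e^{\lambda^2/2}\quad\text{for all real }\lambda .$$
Letting $\lambda\to\infty$ gives $r\le1$. This is the upper bound in (5), which improves the usual infrared bound by a factor two.

The lower bound follows from Bogoliubov's inequality $|\langle[\Gamma,A]\rangle|^2\le\langle A^2\rangle D_\Gamma$, as in his $1/k^2$ theorem. Take $\Gamma=\sum_xf_k(x)\hat n_x$ and $A=L^2\mathcal J^\dagger\big(X_0^{(1)}X_k^{(2)}-X_0^{(2)}X_k^{(1)}\big)\mathcal J$. Then
$$|\langle[\Gamma,A]\rangle|=\frac{n_0V-n_k}{\sqrt V},\qquad D_\Gamma=2\beta\tilde\varepsilon_k,\qquad \tilde\varepsilon_k=\sum_xt(x)(1-\cos k\cdot x)\langle b_0^\dagger b_x\rangle .$$
Both $|X_0|^2$ and $|X_k|^2$ have bounded variance, so $\langle A^2\rangle\le L^4\,\mathsf E|X_0|^2|X_k|^2=n_0Vn_k+O(L^4)$. This yields $n_k\ge(1-o(1))\,n_0T/2\tilde\varepsilon_k$. The first lower bound in (5) follows from $\tilde\varepsilon_k\le n\varepsilon_k$.

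For the second, let $d(x)=\langle b_0^\dagger b_x\rangle-n_0=V^{-1}\sum_q'n_q\cos q\cdot x$. By (9), $V^{-1}\sum'n_q^{4/3}\le C$. Also $V^{-1}\sum_qY_j(q)^4\le C(\kappa_j+1/V)$. Hölder's inequality gives
$$\sum_xy_j(x)d(x)^2=V^{-2}{\sum_{q,q'}}'n_qn_{q'}Y_j(q-q')\le C(\kappa_j+1/V)^{1/4}.$$
The fourth moment of $y_j$ is $O(\kappa_j^{-2})$, so $\sum_xy_j(x)(1-\cos k\cdot x)^2\le C(1-Y_j(k))^2$. Apply the Schwarz inequality for each $j$ and use $\kappa_j(1-Y_j)=\omega_kY_j$. The result is $|\tilde\varepsilon_k-n_0\varepsilon_k|\le C\omega_k+CV^{-1/8}\varepsilon_k$, which completes the proof of (5).

For a comparison with [1,2], let $t_L$ be the value of $\varepsilon_k/\omega_k$ at $|\nu|=1$. It plays the role of $\hbar^2/2m$ and defines the thermal wavelength $\lambda_T=(4\pi t_L/T)^{1/2}$. Multiplying $\omega_k$ by four turns $Y_j$ into $Y_{j+1}$. The difference of the sums in (2) is therefore bounded by a telescoping sum, and $0\le t_L-\varepsilon_k/\omega_k\le C(1+\ln|\nu|)$. With (9) this gives the square summable bound
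$$(\lambda_T/L)^2\,n_k\le C(1+\ln|\nu|)/|\nu|^2 .$$
We may thus insert (5) term by term into (3) and (4). In particular the variance is of exact order $(L/\lambda_T)^4$, and the error in (3) is of lower order. The sum $\sum'n_k(1-\xi_k^2)$ has third cumulant $-8\sum'n_k^3$, of order $(L/\lambda_T)^6$, so it does not become Gaussian.

Three choices of the couplings are of particular interest. In each, the $g_j$ are independent and uniformly distributed, and $0<\gamma\le1$ is arbitrary.

(a) Take $g_j\in[0,L^{-1/100}]$ for $2^j\le L$, and $g_j=0$ otherwise. The tail vanishes as $L\to\infty$. The free energy density tends to that of the nearest neighbour model, and $t_L\to1$.

(b) Take $g_j\in[0,\gamma/(j+1)^2]$. The couplings do not depend on $L$, the hopping has a finite second moment, and $t_L$ has a finite limit.

(c) Take $g_j\in[0,\gamma/(j+1)]$. Then almost surely $t_L\to\infty$, although no faster than $\ln\ln L$.

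In (b) and (c), the sum of $1/L$ over the sizes at which the couplings are not typical has finite expectation. For almost every fixed Hamiltonian, our results therefore hold for all even $L$ outside a set of density zero.

In all three cases $\varepsilon_k/t_Lk^2\to1$ at fixed $\nu$, by the telescoping bound, since either the $g_j$ tend to zero or $t_L$ diverges. For typical couplings with $n_0\ge n_*$ we obtain
$$\Big(\frac{n_0}{n}\Big)^2B-o(1)\;\le\;\frac{\langle\delta\hat N_0^2\rangle}{(L/\lambda_T)^4}\;\le\;B+o(1),\qquad B=\frac1{2\pi^2}{\sum_{\nu\in\mathbb Z^3}}'\,\frac1{|\nu|^4}.\tag{22}$$
Here $B\simeq0.8375$ is the constant of [2]. In cases (a) and (b) this is the $T^2V^{4/3}$ law. The upper bound is half the value for a canonical ideal gas with the same dispersion. In case (c) the two sides of (5) coincide in the limit. The ratio in (22) then tends to $B$. The truncation argument used for (4) applies equally on the scale $(L/\lambda_T)^2$, because the errors in (12), (20) and (21) decay as powers of $L$. It gives
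$$\frac{\delta\hat N_0}{(L/\lambda_T)^2}\ \longrightarrow\ \frac1{2\pi}{\sum_{\nu\in\mathbb Z^3}}'\,\frac{1-\xi_\nu^2}{|\nu|^2}\tag{23}$$
in distribution, independently of $T$, $U$ and the condensate fraction.

Some restriction on the couplings is necessary. For $U=2$ and $g=0$, the Hamiltonian (1) is unitarily equivalent to the Heisenberg antiferromagnet, which is ordered at low temperature [12,23]. The condensate amplitude consists of two components of the Néel vector, whose direction is uniform on the sphere. Commutators of these components are negligible at leading order. The polar angle has $\overline{\sin^4\vartheta}=\frac65\big(\overline{\sin^2\vartheta}\big)^2$, so $\langle\delta\hat N_0^2\rangle\ge\frac15\langle\hat N_0\rangle^2-O(V)$. At this point (3) fails, although there is a condensate.

To summarize, for hard core bosons with generic hopping the relation $\langle\delta\hat N_0^2\rangle=2\sum'n_k^2$ is asymptotically exact throughout the condensed phase. The distribution of $\hat N_0$ is that of a weighted sum of squared Gaussians, with weights given by the momentum distribution. The proof uses half filling and the grand canonical ensemble, and it does not cover continuum liquids or the single point $g=0$. In cases (a) and (b) the prefactor is fixed by $n_k$ and bounded by (22). Expressing it through the superfluid density, as in [3], requires Josephson's relation for $n_k$, which we have not proved. We have not tried to optimize the exponents in the error terms.

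&nbsp;

[1] S. Giorgini, L. P. Pitaevskii and S. Stringari, Phys. Rev. Lett. **80**, 5040 (1998).

[2] F. Meier and W. Zwerger, Phys. Rev. A **60**, 5133 (1999).

[3] W. Zwerger, Phys. Rev. Lett. **92**, 027203 (2004).

[4] M. Göckeler and H. Leutwyler, Nucl. Phys. B **350**, 228 (1991).

[5] V. V. Kocharovsky, Vl. V. Kocharovsky and M. O. Scully, Phys. Rev. Lett. **84**, 2306 (2000).

[6] S. P. Rath and W. Zwerger, Phys. Rev. A **82**, 053622 (2010).

[7] V. I. Yukalov, arXiv:2604.02662.

[8] For a review see M. B. Kruk et al., arXiv:2502.10880.

[9] E. Buffet and J. V. Pulé, J. Math. Phys. **24**, 1608 (1983); S. Chatterjee and P. Diaconis, J. Phys. A **47**, 085201 (2014).

[10] A. Deuchert, P. T. Nam and M. Napiórkowski, arXiv:2501.19396.

[11] A. Deuchert, M. Napiórkowski and B. Ruba, arXiv:2609.12804.

[12] F. J. Dyson, E. H. Lieb and B. Simon, J. Stat. Phys. **18**, 335 (1978).

[13] OpenAI, *Bose–Einstein condensation at positive temperature in the dilute hard-sphere gas*, preprint, github.com/openai/math (2026).

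[14] OpenAI, *The spherical magnetization law for the three-dimensional quantum Heisenberg ferromagnet*, preprint, github.com/openai/math (2026).

[15] J. Fröhlich, R. Israel, E. H. Lieb and B. Simon, Commun. Math. Phys. **62**, 1 (1978).

[16] J. Fröhlich and E. H. Lieb, Commun. Math. Phys. **60**, 233 (1978).

[17] A. B. Harris, J. Math. Phys. **8**, 1044 (1967); H. Falk and L. W. Bruch, Phys. Rev. **180**, 442 (1969).

[18] S. Ghirlanda and F. Guerra, J. Phys. A **31**, 9149 (1998); for quantum spins see C. Itoi, arXiv:1811.04386.

[19] M. Lewin, P. T. Nam and N. Rougerie, Invent. Math. **224**, 315 (2021).

[20] T. Asano, J. Phys. Soc. Jpn. **29**, 350 (1970); M. Suzuki and M. E. Fisher, J. Math. Phys. **12**, 235 (1971); F. Dunlop, Commun. Math. Phys. **69**, 81 (1979).

[21] Y.-B. Choe, J. G. Oxley, A. D. Sokal and D. G. Wagner, Adv. Appl. Math. **32**, 88 (2004).

[22] D. Iagolnitzer and B. Souillard, Phys. Rev. B **19**, 1515 (1979).

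[23] T. Kennedy, E. H. Lieb and B. S. Shastry, J. Stat. Phys. **53**, 1019 (1988).
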